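\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\p}{\mathbb{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\md}{\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\bs}{\mathbf{s}}
\newcommand{\sa}{\mathsf{a}}
\newcommand{\sfb}{\mathsf{b}}
\newcommand{\sfc}{\mathsf{c}}
\newcommand{\sd}{\mathsf{d}}

\title{On distances in the trace of planar random walk}
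\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Graph distances in the trace of planar simple random walk are conjectured to agree with Euclidean distances up to subpolynomial factors. We prove a sharp form of this prediction for a positive proportion of pairs at every polynomial scale below the diameter. For each $a<1$ and $\eta>0$, a positive proportion of the pairs of points that are $n^a$ steps apart on an $n$-step walk have graph distance at most $1+\eta$ times their lattice distance, and this proportion tends to one as $a\downarrow 0$. On the torus of side $N$, typical distances in the trace are asymptotic to lattice distances as soon as the running time is much larger than $N^2\log N$, which is optimal. The proofs rest on a new correlation inequality between random walk local times and the XY model. The conjecture at the scale of the diameter remains open.
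\end{abstract}

\section{Introduction}

\subsection{Distances at mesoscopic scales}

Let $(S_i)_{i\geq 0}$ be simple random walk on $\Z^2$ started at the origin. Its \textbf{trace} at time $n$ is the graph formed by the vertices visited and the edges crossed in the first $n$ steps. We write $D_n$ for the graph metric on the trace, with $D_n(x,y)=\infty$ if $x$ or $y$ has not been visited, and write $|x|$ for the $\ell^1$ norm. Thus $D_n(x,y)\geq |x-y|$.

The growth of $D_n$ was studied by Burdzy and Lawler \cite{BL}. The distance $D_n(0,S_n)$ is at least the displacement, which has exponent $1/2$. It is at most the length of the loop-erasure, which has exponent $5/8$ \cite{Kenyon}. B\"aumler and Hutchcroft \cite{BH} recently proved that the corresponding exponent $\theta$ for Brownian motion exists, as an instance of a theorem on self-similar random quotients of the line. They record the conjecture that $\theta=1/2$, which is supported by simulations \cite{DMS,MGH,ZDH}. In other words, although the trace is a fractal with holes of all sizes, its geodesics should not be fractal.

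We prove that distances take the conjectured value, with the optimal constant, at every polynomial scale below $\sqrt n$ with probability bounded away from zero.

\begin{theorem}\label{thm:plane}
Let $\eta\in(0,1)$. There exists $C(\eta)<\infty$ such that
\begin{equation}\label{eq:plane1}
\p\bigl(D_n(0,x)>(1+\eta)|x|\bigr)\leq C(\eta)\,\frac{\log (2|x|)}{\log n}
\end{equation}
for every $n\geq 2$ and $x\neq 0$. Moreover, for each $0<a<1/2$ there exists $p(a,\eta)>0$ such that
\begin{equation}\label{eq:plane2}
\p\bigl(D_n(0,x)\leq(1+\eta)|x|\bigr)\geq p(a,\eta)
\end{equation}
for all sufficiently large $n$ and all $|x|\leq n^a$.
\end{theorem}

For $|x|\leq\sqrt n$, the probability that $x$ has not been visited by time $n$ is of order $\log(2|x|)/\log n$ \cite{ET}. The estimate \eqref{eq:plane1} is therefore sharp. Up to a constant factor, the trace is no more likely to lack an almost straight route to $x$ than it is to miss $x$ altogether.

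\medskip
\noindent\textbf{Formulation in terms of time.} The next theorem concerns pairs of points on the walk, as in the definition of $\theta$.

\begin{theorem}\label{thm:time}
For each $a,\eta\in(0,1)$ there exists $q(a,\eta)>0$, with $q(a,\eta)\to1$ as $a\downarrow0$, such that the following holds. Let $m=\lfloor n^a\rfloor$. With probability tending to $1$ as $n\to\infty$, at least $q(a,\eta)n$ of the times $0\leq i\leq n-m$ satisfy
\[
D_n(S_i,S_{i+m})\leq (1+\eta)\,|S_{i+m}-S_i|.
\]
\end{theorem}

In particular, if for some $a<1$ the distance between typical points $m$ steps apart is $m^{\vartheta+o(1)}$ for a deterministic exponent $\vartheta$, then $\vartheta=1/2$. The only published upper bound for these distances that we know of is the bound $m^{5/8+o(1)}$ coming from loop-erasure.

\subsection{The torus}

Now let the walk run on $(\Z/N\Z)^2$ from any starting point. We keep the notation $D_t$ for the metric on the trace at time $t$, and write $|x-y|$ for the graph distance in the full torus.

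\begin{theorem}\label{thm:torus}
There exist positive constants $c$ and $C$ such that
\[
\p\bigl(D_t(x,y)>|x-y|+\eta N\bigr)\leq \frac{C}{\eta}\exp\left[-\frac{ct}{N^2\log N}\right]
\]
for every $N\geq 300$, $t\geq 1$, $\eta\in(0,1)$ and $x,y\in(\Z/N\Z)^2$.
\end{theorem}

Thus, when $t/(N^2\log N)\to\infty$, the rescaled distances between any fixed number of uniform points converge to those of the flat $\ell^1$ torus. This fails when $t=O(N^2\log N)$, since a uniform point is then unvisited with probability bounded below. The cover time is of the larger order $N^2\log^2N$ \cite{DPRZ}.

\subsection{The scope of the results}

We do \emph{not} prove that $\theta=1/2$. That conjecture corresponds to the endpoint $a=1$ in Theorem~\ref{thm:time}, and it does not follow from the case $a<1$. The short paths we construct from $S_i$ to $S_{i+m}$ use parts of the walk outside the time interval $[i,i+m]$.

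What the proof needs is that the walk makes at least a large multiple of $\log N$ separate visits to a region of diameter $N$ (Theorem~\ref{thm:excursions}). This has probability bounded below when $N\leq n^{a}$ with $a<1/2$, whereas there are typically only a bounded number of visits when $N=\sqrt n$. Order $\log N$ visits still leave a positive fraction of the region unvisited.

\subsection{Methods and related literature}

\noindent\textbf{Higher dimensions.} For $d\geq3$, distances in the trace on the torus at the time when it has positive density were studied by \v{C}ern\'y and Popov \cite{CP} and by Procaccia and Shellef \cite{PS}, using transience. Theorem~\ref{thm:torus} is a planar counterpart of these results at high density. For the distance exponent of three-dimensional Brownian motion see \cite{BH,Shiraishi}.

\medskip
\noindent\textbf{The Gaussian free field.} The closest earlier results concern level sets of the planar free field and the critical loop soup. Ding and Li \cite{DL} found crossings of length $N^{1+o(1)}$, and Ding and Wirth \cite{DW} obtained the bound $N(\log N)^{1/4}$ on the metric graph. From these papers we take the idea of exploring a metric ball and examining the field on its boundary, averaged against harmonic measure. For the free field this average is a martingale. The results do not transfer to the random walk through the isomorphism theorems \cite{Lupu}, since these add an independent loop soup to the trace and the short paths may use the loops.

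\medskip
\noindent\textbf{Outline of the proof.} In place of the martingale we count the excursions that arrive at the explored set from far away. Cutting such an excursion where it first arrives leaves a path with a free end, so we must compare the law of the local times with and without an extra such path. Theorem~\ref{thm:correlation} does this on an arbitrary network: the Radon--Nikodym derivative is at most the square root of the local time divided by a magnetization in an XY model. Its proof combines Ginibre's inequality \cite{Ginibre} with the last-exit-tree formula for the density of local times \cite{MRT,HKST} (see also \cite{BHK}).

In Section~\ref{sec:crossing} we bound this magnetization from below. We use Chelkak's estimates for rough planar domains \cite{Chelkak} and a comparison with a hierarchical model, following an idea of Dyson \cite{Dyson}. We then obtain crossings of linear length by applying Cauchy--Schwarz to escape probabilities, much as in the classical bound on the intersection exponent \cite{Lawler}. In Section~\ref{sec:main} we use these crossings to repair a lattice geodesic, keeping track of excursion counts across scales as in \cite{DPRZ}.

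Throughout, $c$ and $C$ denote positive constants that may change from line to line, and are universal unless indicated otherwise. We use standard random walk estimates from \cite{LL} without further comment: gambler's ruin, the Harnack inequality, and Green function and heat kernel bounds in boxes.

\section{A correlation inequality for local times}\label{sec:correlation}

Let $V$ be a finite set, let $W:V^2\to[0,\infty)$ be symmetric, and let $\lambda:V\to(0,\infty)$ and $f:V\to[0,\infty)$. In this section a \textbf{path} $\gamma$ is a sequence of vertices $x_0,\ldots,x_n$, $n\geq0$, with holding times $t_0,\ldots,t_n>0$. Its local time at $y$ is $\ell^\gamma_y=\sum_i t_i\one(x_i=y)$. Let $\mu_x$ be the measure on paths given by
\[
\mu_x(\md\gamma)=\one(x_0=x)\,f(x_n)\prod_{i=0}^{n-1}W(x_i,x_{i+1})\prod_{i=0}^ne^{-\lambda(x_i)t_i}\,\md t_i,
\]
which we assume to be finite, and let $\mu=\sum_xf(x)\mu_x$. Fix $u>0$. Let $\cE$ be a Poisson process of intensity $u\mu$, whose elements we call \textbf{excursions}, and let $\ell=\sum_{\gamma\in\cE}\ell^\gamma$.

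For $K\subseteq V$ and $y,z\in K$ define
\[
W_K(y,z)=\sum\frac{\prod_{i=0}^{n-1}W(x_i,x_{i+1})}{\prod_{i=1}^{n-1}\lambda(x_i)},
\qquad
f_K(y)=\sum\frac{f(x_n)\prod_{i=0}^{n-1}W(x_i,x_{i+1})}{\prod_{i=1}^{n}\lambda(x_i)}.
\]
The first sum is over sequences $y=x_0,\ldots,x_n=z$ with $n\geq1$ and $x_1,\ldots,x_{n-1}\notin K$. The second is over sequences $y=x_0,\ldots,x_n$ with $n\geq0$ and $x_1,\ldots,x_n\notin K$. Given $l\in(0,\infty)^K$, let $\langle\cdot\rangle_l$ denote expectation in the \textbf{XY model} on $(\R/2\pi\Z)^K$ with density proportional to
\begin{equation}\label{eq:XY}
\exp\Biggl[\sum_{y,z\in K}W_K(y,z)\sqrt{l_yl_z}\cos(\phi_y-\phi_z)+2\sqrt u\sum_{y\in K}f_K(y)\sqrt{l_y}\cos\phi_y\Biggr].
\end{equation}
Let $m^K_x(l)=\langle\cos\phi_x\rangle_l$ be the magnetization at $x$.

Ginibre's inequality \cite{Ginibre} states that, in any XY model with non-negative couplings and fields,
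\begin{equation}\label{eq:Ginibre}
\langle\cos(p\cdot\phi)\cos(p'\cdot\phi)\rangle\geq\langle\cos(p\cdot\phi)\rangle\langle\cos(p'\cdot\phi)\rangle\geq0
\end{equation}
for all integer vectors $p$ and $p'$. In particular, magnetizations are increasing in the couplings and fields.

\begin{theorem}\label{thm:correlation}
Let $x\in K\subseteq V$, and let $F:[0,\infty)^K\to[0,\infty)$ be measurable and vanish outside $(0,\infty)^K$. Then
\[
\sqrt u\int\E\Bigl[(m_x^KF)\bigl((\ell+\ell^\gamma)|_K\bigr)\Bigr]\,\mu_x(\md\gamma)\leq\E\Bigl[\sqrt{\ell_x}\,F(\ell|_K)\Bigr].
\]
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:correlation}]
Discarding the excursions that avoid $K$ and deleting all visits to $V\setminus K$ replaces $(V,W,f)$ by $(K,W_K,f_K)$. We may therefore assume that $K=V$. For $j\in\{0,1,2\}$ define a measure $Z_j$ by
\[
Z_j[F]=u^{j/2}\int\E\bigl[F(\ell+\ell^{\gamma_1}+\cdots+\ell^{\gamma_j})\bigr]\,\mu_x(\md\gamma_1)\cdots\mu_x(\md\gamma_j).
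\]
We compute the density $\Phi_j$ of $Z_j$ on $(0,\infty)^V$.

Add a vertex $\partial$ at which the excursions begin and at which all paths end. Set $w(y,z)=W(y,z)$ and $w(y,\partial)=w(\partial,y)=\sqrt u f(y)$ for $y,z\in V$, and $w(\partial,\partial)=0$. Consider a list consisting of $\gamma_1,\ldots,\gamma_j$ followed by $M$ excursions, which together visit every vertex. Let $k(y,z)$ be the total number of steps from $y$ to $z$, and let $d_y=\sum_zk(y,z)$. Then $d_\partial=M$ and
\[
\operatorname{div}k(y):=\sum_z\bigl(k(y,z)-k(z,y)\bigr)=j\one_x(y)\qquad\text{for }y\in V.
\]
Ignoring holding times, the list is determined by the order in which the steps out of each vertex are taken. The last steps out of the vertices of $V$ form a tree directed towards $\partial$, that is, a map $\tau:V\to V\cup\{\partial\}$ without cycles. Conversely, every choice of orders whose last steps form such a tree arises from a list. This is the bijection of the BEST theorem, applied to the Eulerian digraph obtained by adding $j$ edges from $\partial$ to $x$ and using these first. The number of lists with counts $k$ is therefore
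\[
\frac{M!}{\prod_{y,z}k(y,z)!}\sum_\tau\prod_{y\in V}(d_y-1)!\,k(y,\tau(y)).
\]
Each list has weight $e^{-u|\mu|}(M!)^{-1}\prod_{y,z}w(y,z)^{k(y,z)}$, where $|\mu|$ is the total mass of $\mu$. The $d_y$ holding times at $y$ contribute the density $l_y^{d_y-1}e^{-\lambda(y)l_y}/(d_y-1)!$. Hence
\[
\Phi_j(l)=e^{-u|\mu|-\sum_y\lambda(y)l_y}\sum_\tau\ \sum_{\operatorname{div}k=j\one_x}\ \prod_{y,z}\frac{w(y,z)^{k(y,z)}}{k(y,z)!}\prod_{y\in V}k(y,\tau(y))\,l_y^{d_y-1}.
\]

For fixed $\tau$, let $k'$ be obtained from $k$ by removing one step along each edge $(y,\tau(y))$. Then $\operatorname{div}k'=j\one_x+q_\tau$, where $q_\tau(y)=|\tau^{-1}(y)|-1$. Writing $l_\partial=1$, the inner sum becomes
\[
l_x^{j/2}\prod_{y\in V}w(y,\tau(y))\,l_y^{q_\tau(y)/2}\sum_{\operatorname{div}k'=j\one_x+q_\tau}\ \prod_{y,z}\frac{(w(y,z)\sqrt{l_yl_z})^{k'(y,z)}}{k'(y,z)!}.
\]
With $\phi_\partial=0$, the function \eqref{eq:XY} equals $\exp[\sum_{y,z}w(y,z)\sqrt{l_yl_z}\,e^{i(\phi_y-\phi_z)}]$. Expanding the exponential shows that the sum over $k'$ is its Fourier coefficient at $j\one_x+q_\tau$. We conclude that
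\begin{equation}\label{eq:density}
\Phi_j(l)=l_x^{j/2}\sum_\tau A_\tau(l)\,\bigl\langle\cos(q_\tau\cdot\phi+j\phi_x)\bigr\rangle_l,
\end{equation}
where the coefficients $A_\tau(l)$ are non-negative and do not depend on $j$.

By \eqref{eq:Ginibre},
\[
2\langle\cos\phi_x\rangle_l\,\langle\cos(q_\tau\cdot\phi+\phi_x)\rangle_l\leq\langle\cos(q_\tau\cdot\phi)\rangle_l+\langle\cos(q_\tau\cdot\phi+2\phi_x)\rangle_l.
\]
Together with \eqref{eq:density} this gives
\begin{equation}\label{eq:three}
2m^K_x\,l_x^{-1/2}\,\Phi_1\leq\Phi_0+l_x^{-1}\Phi_2.
\end{equation}

It remains to identify $\Phi_2$. Reversing $\gamma_1$ and joining it to $\gamma_2$ produces an excursion $\gamma$ with a marked time at which it is at $x$. Once the mark is forgotten, the image of $\mu_x\otimes\mu_x$ is $\ell_x^\gamma\,\mu(\md\gamma)$. By the Mecke equation,
\[
Z_2[F]=u\int\ell_x^\gamma\,\E F(\ell+\ell^\gamma)\,\mu(\md\gamma)=\E[\ell_xF(\ell)].
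\]
Thus $\Phi_2=l_x\Phi_0$ almost everywhere, and \eqref{eq:three} becomes $m_x^K\Phi_1\leq\sqrt{l_x}\,\Phi_0$. Integrating against $F$ proves the claim.
\end{proof}

\begin{remark}
Equality holds when $K=\{x\}$, since there is then a single tree and $q_\tau=0$. The point of the theorem is that it applies after conditioning on the local times at any number of other vertices.
\end{remark}

\section{Crossings of linear length}\label{sec:crossing}

Let $\rho\geq2$ be an integer. We apply the setup of Section~\ref{sec:correlation} to the rectangle
\[
V=R=\{1,\ldots,5\rho\}\times\{1,\ldots,\rho\}.
\]
We take $W$ to be the adjacency matrix, $\lambda\equiv4$, and $f$ the indicator of the union of the first and last columns. Then $\mu_x$ is the law of continuous-time simple random walk from $x$ up to its exit from $R$, restricted to the event that it leaves through the left or right side. In particular $|\mu_x|\leq1$ and $\E\ell_x=u|\mu_x|^2\leq u$.

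Let $T$ be the graph distance from the first column to column $4\rho$ in the union of the traces of the excursions in $\cE$.

\begin{proposition}\label{prop:crossing}
There exist positive constants $c$ and $C$ such that if $u\geq C\log\rho$ then
\[
\p(T=\infty)\leq e^{-cu}\qquad\text{and}\qquad\E[T\one(T<\infty)]\leq C\rho.
\]
\end{proposition}

\subsection{A one-dimensional XY model}

We first show that an XY chain with inverse-square couplings is ordered when the inverse temperature is logarithmically large.

\begin{lemma}\label{lem:chain}
There exists a constant $C$ such that the following holds. Let $n\geq2$ and let $w_1,\ldots,w_n>0$ have sum $1$ and satisfy $1/16\leq w_i/w_{i+1}\leq16$ for all $i<n$. Consider the XY model with density proportional to
\[
\exp\Biggl[\beta\sum_{i<j}\frac{w_iw_j}{(w_i+\cdots+w_j)^2}\cos(\phi_i-\phi_j)+\beta\sum_iw_i\cos\phi_i\Biggr].
\]
Then $\langle\cos\phi_k\rangle\geq1/2$ for every $k$ with $\beta\geq C\log(n/w_k)$.
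\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:chain}]
\emph{Reduction to a hierarchical model.} Write $w(I)=\sum_{i\in I}w_i$. Every interval $I$ with at least two elements can be split into two intervals $I'$ and $I''$, each of weight at least $w(I)/20$. Indeed, choose $j\in I$ such that the parts of $I$ to the left and to the right of $j$ both have weight at most $w(I)/2$. If either has weight at least $w(I)/20$, take it as $I'$. Otherwise $w_j>\frac9{10}w(I)$, so a neighbour of $j$ in $I$ has weight greater than $w(I)/20$, a contradiction.

Splitting repeatedly, starting from $\{1,\ldots,n\}$, gives a binary tree of intervals. We call the intervals that are split \emph{nodes}. If $J$ is a node and $i\in J$, at most $C\log(w(J)/w_i)$ nodes $I$ satisfy $i\in I\subseteq J$. Since a probability measure on $n$ points has entropy at most $\log n$, it follows that
\begin{equation}\label{eq:entropy}
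\sum_{I\subseteq J}\frac{w(I)}{w(J)}\leq C\sum_{i\in J}\frac{w_i}{w(J)}\log\frac{w(J)}{w_i}\leq C\log n,
\end{equation}
where the first sum is over nodes.

Let $\sigma_i=(\cos\phi_i,\sin\phi_i)$, let $\bs_I=w(I)^{-1}\sum_{i\in I}w_i\sigma_i$, and let $r_I=\|\bs_I\|_2$. We represent the field by an extra spin $\sigma_0=\bs_{\{0\}}$ and an extra \emph{top node} $\{0,\ldots,n\}$, whose children are $\{0\}$ and $\{1,\ldots,n\}$. Put $B=\beta/22$, and for the rest of the proof let $\p$ and $\E$ refer to the measure on $(\sigma_0,\ldots,\sigma_n)$ with density proportional to
\[
\exp\Bigl[B\sum_I\bs_{I'}\cdot\bs_{I''}\Bigr].
\]
Each pair $1\leq i<j\leq n$ is separated at exactly one node $I$. Its coupling is $Bw_iw_j/(w(I')w(I''))\leq\beta w_iw_j/w(I)^2$. By \eqref{eq:Ginibre} and rotation invariance, it suffices to prove that $\E[\sigma_k\cdot\sigma_0]\geq1/2$.

\smallskip
\emph{The angles.} Let $\alpha_I\in(-\pi,\pi]$ be the angle from $\bs_{I'}$ to $\bs_{I''}$, and let
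\[
X_I=B\,r_{I'}r_{I''}(1-\cos\alpha_I).
\]
Under the uniform measure on spins the $\alpha_I$ are independent and uniform, and $r_J$ is a function of $(|\alpha_I|)_{I\subseteq J}$. List the nodes so that each comes after its descendants. We claim that
\begin{equation}\label{eq:vonMises}
\E\bigl[e^{X_I/2}\bigm|\alpha_J\text{ for $J$ listed before }I\bigr]\leq C_0
\end{equation}
for a universal constant $C_0$.

The conditioning turns each maximal interval among the singletons and the earlier nodes into a rigid block that can only rotate. Two of these blocks are $I'$ and $I''$. If $I$ is not the top node, the exponent of the density has the form $B\,\bs_{I'}\cdot\bs_{I''}+\bs_I\cdot\mathbf v+U$, where $\mathbf v$ and $U$ depend only on the other blocks. Averaging over a common rotation of $I'$ and $I''$ turns $e^{\bs_I\cdot\mathbf v}$ into an increasing function of $r_I$, and $r_I$ is decreasing in $|\alpha_I|$. The conditional density of $\alpha_I$ is therefore $e^{-X_I}$ times a non-increasing function of $|\alpha_I|$. This is also true of the top node, for which that function is constant. Hence the left side of \eqref{eq:vonMises} is at most $z(\kappa/2)/z(\kappa)$, where $\kappa=Br_{I'}r_{I''}$ and
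\[
z(\kappa)=\int_{-\pi}^\pi e^{-\kappa(1-\cos\alpha)}\,\md\alpha\asymp(1+\kappa)^{-1/2}.
\]
This proves \eqref{eq:vonMises}.

\smallskip
\emph{The lengths.} For each node $J$ other than the top node let $Y_J=\sum_{I\subseteq J}X_I\,w(I)/w(J)$. By Jensen's inequality, the conditional expectation of $e^{tX_I/2}$ in \eqref{eq:vonMises} is at most $C_0^t$ for $t\in[0,1]$. Thus \eqref{eq:entropy} gives $\E e^{Y_J/2}\leq n^C$. The event $\mathcal A$ that $Y_J\leq B/2$ for every such $J$ therefore has $\p(\mathcal A^c)\leq n^Ce^{-B/4}$.

We claim that all the lengths $r_J$ are at least $1/2$ on $\mathcal A$. For a node $I$ below the top, put $t=w(I')/w(I)$ and $\bar r=tr_{I'}+(1-t)r_{I''}$. Then
\[
\bar r^2-r_I^2=2t(1-t)X_I/B\leq X_I/(2B).
\]
If $r_{I'},r_{I''}\geq1/2$ it follows that $r_I\geq\bar r-X_I/B$. So if all strict descendants of $J$ have length at least $1/2$, iterating this inequality gives $r_J\geq1-Y_J/B$. The claim follows by induction.

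\smallskip
\emph{Conclusion.} The density depends on the angles only through their absolute values. Given these, the signs of the $\alpha_I$ are independent and uniform. The angle from $\sigma_0$ to $\sigma_k$ is a sum $\sum_{I\ni k}\pm\delta_I$. Here $\delta_I=|\alpha_I|$ at the top node, and otherwise $\delta_I\leq|\alpha_I|$ is the unsigned angle between $\bs_I$ and the vector of its child containing $k$. Each $\delta_I$ is determined by the absolute values, and its sign by the sign of $\alpha_I$. Hence
\[
\E[\sigma_k\cdot\sigma_0]=\E\prod_{I\ni k}\cos\delta_I.
\]
On $\mathcal A$ we have $1-\cos\delta_I\leq4X_I/B$. Since $\prod_ix_i\geq1-\sum_i(1-x_i)$ for $x_i\in[-1,1]$, we obtain
\[
\E[\sigma_k\cdot\sigma_0]\geq1-\frac4B\sum_{I\ni k}\E X_I-2\p(\mathcal A^c)\geq1-\frac{C(1+\log(1/w_k))}{B}-2n^Ce^{-B/4}.
\]
This is at least $1/2$ when $\beta$ is a large enough multiple of $\log(n/w_k)$.
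\end{proof}

\subsection{Magnetization on the boundary of a connected set}

We call $K\subseteq R$ \textbf{admissible} if it is connected, contains the first column, and is contained in the first $4\rho$ columns. Write $\mathbf P_z$ for the law of simple random walk from $z$. For $x\in K$ let
\[
h_K(x)=\sum_{z\text{ in the last column}}\mathbf P_z(\text{the walk hits $K$ before leaving $R$, and does so at }x).
\]
There is a universal constant $c_0\in(0,1]$ such that
\begin{equation}\label{eq:mass}
c_0\leq\sum_{z\text{ in the last column}}\mathbf P_z(\text{the walk leaves $R$ through the left side})\leq\sum_{x\in K}h_K(x)\leq1.
\end{equation}
The first inequality is standard. The last holds because each of the $\rho$ walks reaches column $4\rho$ before column $5\rho+1$ with probability $1/(\rho+1)$.

We need the following estimates of Chelkak. Let $\Omega\subset\Z^2$ be finite, with both $\Omega$ and $\Z^2\setminus\Omega$ connected. The union of the unit squares centred at the points of $\Omega$ is bounded by a Jordan curve. This curve cyclically orders the \textbf{boundary edges} $e=(e^-,e^+)$, where $e^-\in\Omega$ and $e^+\notin\Omega$. Let $Z(e,e')$ be the sum of $4^{-(n+1)}$ over nearest-neighbour paths $e^-=x_0,\ldots,x_n=(e')^-$ in $\Omega$, and extend $Z$ to sets of boundary edges by summation. For distinct boundary edges $\sa,\sfb,\sfc,\sd$ in counterclockwise order, let $[\sa\sfb]$ and $[\sfc\sd]$ be the corresponding closed arcs, and let
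\[
\mathsf X=\left[\frac{Z(\sa,\sfc)Z(\sfb,\sd)}{Z(\sa,\sfb)Z(\sfc,\sd)}\right]^{1/2},\qquad
\mathsf Y=\left[\frac{Z(\sa,\sd)Z(\sfb,\sfc)}{Z(\sa,\sfb)Z(\sfc,\sd)}\right]^{1/2}.
\]
By \cite[Theorem 3.5, Proposition 4.5 and Theorem 4.8]{Chelkak}, for $e\in\{\sa,\sfb\}$ we have
\begin{equation}\label{eq:Chelkak}
Z(e,[\sfc\sd])\asymp\left[\frac{Z(e,\sfc)Z(e,\sd)}{Z(\sfc,\sd)}\right]^{1/2},\quad
\mathsf X^{-1}\asymp1+\mathsf Y^{-1},\quad
Z([\sa\sfb],[\sfc\sd])\asymp\log(1+\mathsf Y),
\end{equation}
with universal constants.

\begin{lemma}\label{lem:magnetization}
There exist positive constants $\eps_0$ and $C$ such that the following holds. Let $K$ be admissible, let $C\log\rho\leq b\leq u$, and let $l\in[b,\infty)^K$. Then $m_x^K(l)\geq1/2$ for every $x\in K$ with $h_K(x)\geq e^{-\eps_0b}$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:magnetization}]
Let $\Omega$ be the component of $R\setminus K$ containing the last column. Its complement in $\Z^2$ is connected, and each of its boundary edges ends either in $K$ or in $\Z^2\setminus R$. These two sets are connected and disjoint, so by planarity the two types of boundary edge do not interlace. The edges ending in $K$ thus form an arc $e_1,\ldots,e_n$, with $2\leq n\leq20\rho^2$. Let $[\sfc\sd]$ be the arc of edges crossing the right side of $R$, and let $h_i=Z(e_i,[\sfc\sd])$. Then
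\[
h_K(y)=\sum_{i:\,e_i^+=y}h_i\qquad\text{for }y\in K.
\]

Set $w_i=h_i/\sum_jh_j$, so that $c_0w_i\leq h_i\leq w_i$ by \eqref{eq:mass}. The number $h_i$ is the probability that the walk from $e_i^-$ leaves $\Omega$ through $[\sfc\sd]$. The vertices $e_i^-$ and $e_{i+1}^-$ are within two steps of each other in $\Omega$, so $1/16\leq w_i/w_{i+1}\leq16$.

Let $i<j$ and apply \eqref{eq:Chelkak} with $\sa=e_i$ and $\sfb=e_j$. The first estimate gives $h_ih_j\asymp\mathsf X\mathsf Y\,Z(e_i,e_j)$. The second gives $\mathsf X\leq C\mathsf Y$. Since $h_i+\cdots+h_j\leq1$, the third gives $\mathsf Y\leq C(h_i+\cdots+h_j)$. Therefore
\[
Z(e_i,e_j)\geq\frac{c\,h_ih_j}{(h_i+\cdots+h_j)^2}=\frac{c\,w_iw_j}{(w_i+\cdots+w_j)^2}.
\]
Keeping only paths in $\Omega$ in the definitions of $W_K$ and $f_K$, we also have
\[
W_K(y,z)\geq\sum_{i:\,e_i^+=y}\ \sum_{j:\,e_j^+=z}Z(e_i,e_j)\qquad\text{and}\qquad f_K(y)\geq\sum_{i:\,e_i^+=y}h_i.
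\]

Now take the model of Lemma~\ref{lem:chain} with $\beta=cb$ for a small constant $c$, and identify $\phi_i$ with $\phi_j$ whenever $e_i^+=e_j^+$. The couplings and fields in \eqref{eq:XY} are at least those of the resulting model. Identification is a limit of increasing couplings, so \eqref{eq:Ginibre} shows that $m_x^K(l)\geq\langle\cos\phi_k\rangle$ whenever $e_k^+=x$. We can choose such a $k$ with $w_k\geq h_K(x)/4$. Then $\log(n/w_k)\leq\log(80\rho^2)+\eps_0b$, and Lemma~\ref{lem:chain} applies if $\eps_0$ is small enough and $C$ is large enough.
\end{proof}

\subsection{Exploring the metric ball}

\begin{proof}[Proof of Proposition~\ref{prop:crossing}]
Let $s=(c_0/8)^2u$ and $b=s/50$. Call $x\in R$ \textbf{high} if $\ell_x\geq s$.

\smallskip
\emph{A regularity event.} Let $\cG$ be the event that both of the following hold:
\begin{enumerate}
\item[(i)] $\ell\geq b$ on the first column;
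\item[(ii)] if $x$ is high and $y\in R$ is adjacent to $x$, then the edge $\{x,y\}$ is crossed and $\ell_y\geq b$.
\end{enumerate}
We claim that $\p(\cG^c)\leq C\rho^2e^{-cu}$. For (i), each vertex of the first column carries a Poisson$(u/4)$ number of excursions consisting of that vertex alone, each with an exponential holding time of mean $1/4$.

For (ii), view $\cE$ as an initial segment of an infinite i.i.d.\ sequence with law $\mu/|\mu|$. Each term is a Markov chain with holding times of mean $1/4$. It jumps from $x$ to $y$ with probability $|\mu_y|/(4|\mu_x|)\geq1/16$. Outside an event of probability $Ce^{-cs}$, the infinite sequence has the following three properties. The first $\lceil2s\rceil$ holding times at $x$ sum to less than $s$. At least $s/10$ of these visits end with a jump to $y$. The first $\lceil s/10\rceil$ holding times at $y$ sum to at least $b$. These properties imply (ii) for the pair $(x,y)$, and a union bound proves the claim.

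\smallskip
\emph{The exploration.} Let $K_0$ be the first column. Let $K_{j+1}$ consist of $K_j$ and all neighbours in $R$ of the high vertices of $K_j$. Write $\Delta_0=K_0$ and $\Delta_j=K_j\setminus K_{j-1}$ for $j\geq1$. Define the decreasing sequence of events
\[
E_j=\{\ell\geq b\text{ on }K_j,\text{ and no high vertex of $K_j$ lies in column }4\rho\}.
\]
On $E_j$ the set $K_j$ is admissible. Each high vertex of $K_j$ is joined to the first column by a path of high vertices of length at most $j$, so
\begin{equation}\label{eq:Ttail}
\p(T>j)\leq\p(E_j)+\p(\cG^c).
\end{equation}
For each admissible $K$, the indicator of $E_j\cap\{K_j=K\}$ is a function $F_K(\ell|_K)$ of the local times in $K$ alone, and $F_K$ vanishes outside $[b,\infty)^K$.

\smallskip
\emph{Counting incoming excursions.} Let $\cN$ be the number of excursions that start in the last column and end in the first. By \eqref{eq:mass} it is Poisson with mean at least $c_0u$, so
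\begin{equation}\label{eq:lower}
\E[\cN\one(E_j)]\geq\tfrac12c_0u\bigl(\p(E_j)-e^{-cu}\bigr).
\end{equation}
Each of these excursions hits every admissible $K$. We apply the Mecke equation to the excursions that start in the last column and hit $K$, and split each at its first visit to $K$. The initial piece does not affect the local times in $K$, so
\[
\E[\cN\one(E_j)]\leq u\sum_K\sum_{x\in K}h_K(x)\int\E\bigl[F_K((\ell+\ell^\gamma)|_K)\bigr]\,\mu_x(\md\gamma).
\]
Since $\sum_KF_K(l|_K)\leq1$ for every $l$, the terms with $h_K(x)<e^{-\eps_0b}$ contribute at most $5\rho^2ue^{-\eps_0b}$. To the remaining terms we apply Lemma~\ref{lem:magnetization} and Theorem~\ref{thm:correlation}, obtaining
\begin{equation}\label{eq:upper}
\E[\cN\one(E_j)]\leq2\sqrt u\;\E\Bigl[\one(E_j)\sum_{x\in K_j}h_{K_j}(x)\sqrt{\ell_x}\Bigr]+5\rho^2ue^{-\eps_0b}.
\end{equation}

If $x\in K_j\setminus\Delta_j$ is high then all its neighbours in $R$ lie in $K_j$, and $h_{K_j}(x)=0$. By \eqref{eq:mass}, the vertices of $K_j\setminus\Delta_j$ thus contribute at most $2\sqrt{us}\,\p(E_j)=\frac14c_0u\,\p(E_j)$ to \eqref{eq:upper}. Comparing with \eqref{eq:lower} gives
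\begin{equation}\label{eq:key}
\p(E_j)\leq\frac{C}{\sqrt u}\,\E\Bigl[\one(E_j)\sum_{x\in\Delta_j}h_{K_j}(x)\sqrt{\ell_x}\Bigr]+C\rho^2e^{-cu}.
\end{equation}
For $j=5\rho^2$ the layer $\Delta_j$ is empty. So \eqref{eq:Ttail} and \eqref{eq:key} give $\p(T=\infty)\leq C\rho^2e^{-cu}$, which proves the first claim.

\smallskip
\emph{Summing over the layers.} We claim that, deterministically,
\begin{equation}\label{eq:squares}
\sum_{j\geq0}\one(E_j)\sum_{x\in\Delta_j}h_{K_j}(x)^2\leq4.
\end{equation}
Fix the sets $K_j$. On $E_j$, the quantity $h_{K_j}(x)^2/4$ is the $\mu$-measure of the paths that start and end in the last column and visit $K_j$ exactly once, at $x$. These sets of paths are disjoint as $j$ and $x\in\Delta_j$ vary, because $j$ is the least index for which the path meets $K_j$. All these paths reach column $4\rho$ from the last column, so their total measure is at most $1$. This proves \eqref{eq:squares}.

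The layers are disjoint, so \eqref{eq:key}, \eqref{eq:squares} and Cauchy--Schwarz yield
\[
\sum_{j=0}^{5\rho^2}\p(E_j)\leq\frac{C}{\sqrt u}\Bigl(\sum_{x\in R}\E\ell_x\Bigr)^{1/2}+C\rho^4e^{-cu}\leq C\rho.
\]
Since $T\leq5\rho^2$ whenever it is finite, the second claim follows from \eqref{eq:Ttail}.
\end{proof}

\section{Proof of Theorems \ref{thm:plane}, \ref{thm:time} and \ref{thm:torus}}\label{sec:main}

\subsection{Excursions and short cycles}

A \textbf{box} is a square in $\Z^2$ whose side contains $\rho=3^j$ vertices for some $j\geq1$. If $Q$ is a box of side $\rho$ and $k$ is odd, we write $kQ$ for the concentric square of side $k\rho$. A \textbf{$Q$-excursion} is a simple random walk started at a prescribed point of the inner boundary of $7Q$, stopped on leaving $11Q$, and conditioned to leave at a prescribed point. All estimates below are uniform in the prescribed points. We will deduce the main theorems from the following statement.

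\begin{theorem}\label{thm:excursions}
Let $\Lambda$ be a box of side $N$, and let $D$ be the graph metric on the union of the traces of $M$ independent $\Lambda$-excursions. Then
\[
\p\bigl(D(x,y)>|x-y|+\eta N\bigr)\leq\frac C\eta\,e^{-cM/\log N}
\]
for every $x,y\in\Lambda$ and $\eta\in(0,1)$.
\end{theorem}

We begin with some standard facts about a single excursion.

\begin{lemma}\label{lem:single}
A $Q$-excursion for a box $Q$ of side $\rho$ has the following properties.
\begin{enumerate}
\item[(a)] Its number of visits to each $z\in Q$ has mean in $[c,C]$ and second moment at most $C\log\rho$.
\item[(b)] It hits any given square of side $\rho/3$ in $3Q$ with probability at least $c$. If $\rho=3$, it crosses all edges that meet $Q$ with probability at least $c$.
\item[(c)] Let $R\subseteq5Q$ be a rectangle with sides $5\rho$ and $\rho$. On an enlarged probability space there is an event of probability $c$, conditionally on which the excursion contains a simple random walk started at a uniform point of $R$ and stopped on leaving $R$.
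\end{enumerate}
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:single}]
The excursion is the Doob transform of simple random walk by a positive harmonic function on $11Q$. By the Harnack inequality this function varies by a bounded factor on $9Q$. Part (a) follows, since the Green function of $11Q$ is of order $1$ between the starting point and $z$, and at most $C\log\rho$ on the diagonal. For (b), simple random walk does what is required before leaving $9Q$ with probability at least $c$.

For (c), choose $t$ uniformly from $\{100\rho^2,100\rho^2+1\}$. For each $z\in R$, simple random walk stays in $9Q$ up to time $t$ and is at $z$ at that time with probability at least $c\rho^{-2}$. Thus the law of the piece of the excursion from time $t$ to its next exit from $R$ is at least $c$ times the desired law. The claim follows by rejection sampling.
\end{proof}

\begin{lemma}\label{lem:cycle}
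Let $Q$ be a box of side $\rho$, and consider the union of the traces of $\nu$ independent $Q$-excursions. Let $L(Q)$ be the least length of a cycle in this union that lies in $3Q\setminus Q$ and surrounds $Q$, with $L(Q)=\infty$ if there is none. If $\nu\geq C\log\rho$ then
\[
\p(L(Q)=\infty)\leq e^{-c\nu}\qquad\text{and}\qquad\E[L(Q)\one(L(Q)<\infty)]\leq C\rho.
\]
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:cycle}]
Let $R$ and $\cE$ be as in Section~\ref{sec:crossing}, and let $R^\circ$ consist of columns $\rho+1,\ldots,4\rho$. We claim that the trace of $\cE$ in $R^\circ$ is stochastically dominated by that of a Poisson$(10u)$ number of independent walks, started at uniform points of $R$ and stopped on leaving $R$.

After its first visit to $R^\circ$, an element of $\cE$ continues according to a measure dominated by the law of simple random walk. It therefore suffices to compare the intensities of the first entrance points. Let $z\in R^\circ$ have a neighbour $z'$ in one of the two squares that make up $R\setminus R^\circ$. Let $\tau$ be the exit time of this square for the walk from $z'$, and let $g$ be the probability that this walk exits through the side opposite to $z$. By reversibility, the intensity of first entrances at $z$ is $ug$ for $\cE$, while a uniformly started walk first enters at $z$ with probability at least $\mathbf E_{z'}[\tau]/(20\rho^2)$. Optional stopping for the squared horizontal displacement gives $\mathbf E_{z'}[\tau]\geq2\rho^2g$, and the claim follows.

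Now $3Q\setminus Q$ is the union of four copies of $R^\circ$, and the corresponding copies of $R$ lie in $5Q$. Let $u$ be a small enough constant multiple of $\nu$. By Lemma~\ref{lem:single}(c), for each copy of $R$ we can couple the excursions so that they contain a Poisson$(10u)$ family of uniformly started walks, except on an event of probability $Ce^{-c\nu}$. When the coupling succeeds and $T<\infty$, the trace crosses $R^\circ$ in the long direction in at most $T$ steps. The union of four such crossings contains a cycle surrounding $Q$. Since $L(Q)\leq9\rho^2$ whenever it is finite, both claims follow from Proposition~\ref{prop:crossing}.
\end{proof}

\subsection{Repairing a lattice geodesic}

\begin{proof}[Proof of Theorem~\ref{thm:excursions}]
We may assume that $M$ is at least a large constant times $\log N$, the claim being trivial otherwise. Subdivide $\Lambda$ repeatedly into nine equal boxes, stopping at side $3$. In this proof all boxes belong to this subdivision, which includes $\Lambda$.

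For a box $Q\neq\Lambda$, mark on the $M$ given paths the successive segments that begin on hitting $7Q$ and end on leaving $11Q$. Let $\nu(Q)$ be their number, and let $\cF_Q$ be generated by what remains of the paths when these segments are replaced by their endpoints. Set $\nu(\Lambda)=M$ and let $\cF_\Lambda$ be trivial. Given $\cF_Q$, the marked segments are independent $Q$-excursions.

Write $Q\prec P$ if $Q\subseteq3P$ and the side of $P$ is three times that of $Q$. In this case $11Q$ and its outer boundary lie in the interior of $7P$. So the $Q$-excursions take place within the $P$-excursions, and $\cF_P\subseteq\cF_Q$.

\smallskip
\emph{Typical points are well visited at every scale.} Fix $z\in\Lambda$, let $\Lambda=Q_0\supset Q_1\supset\cdots$ be the boxes containing $z$, and let $U$ be the total number of visits to $z$. The martingale $U_j=\E[U\mid\cF_{Q_j}]$ satisfies $c\nu(Q_j)\leq U_j\leq C\nu(Q_j)$ by Lemma~\ref{lem:single}(a). The same lemma and the inequality $e^{-x}\leq1-x+x^2/2$ for $x\geq 0$ give $\E e^{-tU}\leq\exp[-tU_0+Ct^2M\log N]$ for $t>0$. Applying Doob's inequality to the submartingale $e^{-tU_j}$, with $t=c/\log N$, we find that $\p(\min_jU_j\leq U_0/2)\leq e^{-cM/\log N}$. Hence there is a constant $a_1\in(0,1)$ such that
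\begin{equation}\label{eq:typical}
\p\bigl(\nu(Q)<a_1M\text{ for some box }Q\ni z\bigr)\leq e^{-cM/\log N}\qquad\text{for every }z\in\Lambda.
\end{equation}

\smallskip
\emph{Critical boxes.} If $Q\prec P$ then, by Lemma~\ref{lem:single}(b), $\nu(Q)$ dominates a Binomial$(\nu(P),c)$ variable given $\cF_P$. Choose a constant $a_2\in(0,1)$ such that $\p(\nu(Q)<a_2\nu(P)\mid\cF_P)\leq e^{-c\nu(P)}$. Call a box \textbf{thin} if $\nu(Q)<a_1a_2M$. Call it \textbf{critical} if it is thin and is not contained in a larger thin box. The event that $Q$ is critical belongs to $\cF_Q$, and $\Lambda$ is not thin.

Let $\cG$ be the event that all of the following hold:
\begin{enumerate}
\item[(1)] if $Q\prec P$ and $P$ is not thin, then $\nu(Q)\geq a_2\nu(P)$;
\item[(2)] if $Q$ has side $3$ and is not thin, then every edge meeting $Q$ is crossed;
\item[(3)] if $\nu(Q)\geq a_1a_2^2M$, then $L(Q)<\infty$;
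\item[(4)] every box $Q$ containing $x$ or $y$ has $\nu(Q)\geq a_1M$.
\end{enumerate}
By Lemmas~\ref{lem:single} and \ref{lem:cycle} and \eqref{eq:typical},
\[
\p(\cG^c)\leq CN^2e^{-cM}+2e^{-cM/\log N}\leq Ce^{-cM/\log N}.
\]

Suppose that $\cG$ holds and that $Q$ is critical. Applying (1) to its parent gives $\nu(Q)\geq a_1a_2^2M$. By (3), $Q$ is then surrounded by a cycle $\mathcal C_Q\subseteq3Q\setminus Q$ in the trace, of length $L(Q)$. Moreover $x,y\notin3Q$. Indeed, if $x\in3Q$ then $Q\prec P$ for a box $P\ni x$, and (1) and (4) would imply that $Q$ is not thin.

\smallskip
\emph{The path.} Let $\Gamma$ be the union of the row of $\Lambda$ through $x$ and the column of $\Lambda$ through $y$. Let $\gamma\subseteq\Gamma$ be a lattice geodesic from $x$ to $y$. On $\cG$, let $H$ be the subgraph of the trace consisting of $x$, the crossed edges of $\gamma$, and the cycles $\mathcal C_Q$ for critical $Q$ meeting $\gamma$. We claim that $y$ belongs to the component $H_x$ of $x$ in $H$.

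Suppose not. Let $z$ be the last vertex of $\gamma$ that belongs to $H_x$ or is enclosed by a cycle $\mathcal C_Q\subseteq H_x$. Then $z\neq y$. The vertex $z$ cannot lie strictly inside such a cycle, as the next vertex of $\gamma$ would then lie inside or on it. So $z\in H_x$, and the next edge of $\gamma$ is not crossed. By (2), $z$ lies in a critical box $Q$. Since $x$ is outside $\mathcal C_Q$ and $z$ is inside, $H_x$ meets $\mathcal C_Q$ and hence contains it. Thus $z$ is strictly inside a cycle $\mathcal C_Q\subseteq H_x$, a contradiction.

It follows that $D(x,y)\leq|x-y|+\Xi$ on $\cG$, where
\[
\Xi=\sum_{Q\text{ meeting }\Gamma}L(Q)\,\one\bigl(Q\text{ is critical},\ \nu(Q)\geq a_1a_2^2M,\ L(Q)<\infty\bigr).
\]
A box of side $\rho$ that meets $\Gamma$ contains at least $\rho$ points of $\Gamma$, and the critical boxes are disjoint. Applying Lemma~\ref{lem:cycle} conditionally on each $\cF_Q$, and then \eqref{eq:typical}, we obtain
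\[
\E\,\Xi\leq C\sum_Q|Q\cap\Gamma|\,\p(Q\text{ is critical})=C\sum_{z\in\Gamma}\p(z\text{ lies in a critical box})\leq CNe^{-cM/\log N}.
\]
The theorem follows by Markov's inequality.
\end{proof}

\subsection{Deduction of the main theorems}

Given a box $\Lambda$, wait until the walk is outside $11\Lambda$. Then mark its successive segments from hitting $7\Lambda$ to leaving $11\Lambda$. Given the rest of the path, these segments are independent $\Lambda$-excursions.

\begin{proof}[Proof of Theorem~\ref{thm:plane}]
Fix $a<1/2$ and $a'=(a+1/2)/2$. Let $n$ be large, let $r=\lfloor n^{a'}\rfloor$, and let $0<|x|\leq n^a$; the case $x=0$ of \eqref{eq:plane2} is trivial. Choose a box $\Lambda$ containing $0$ and $x$ whose side satisfies $|x|<N\leq3|x|$. Let $M$ be the number of $\Lambda$-excursions completed before the walk leaves $[-r,r]^2$. This number is determined by the rest of the path. The walk leaves $[-r,r]^2$ by time $n$ except with probability $Cr^2/n$. Theorem~\ref{thm:excursions}, applied with $\eta/3$, therefore gives
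\begin{equation}\label{eq:mixture}
\p\bigl(D_n(0,x)>(1+\eta)|x|\bigr)\leq\E\min\Bigl\{1,\frac C\eta e^{-cM/\log N}\Bigr\}+Cn^{2a'-1}.
\end{equation}

From any point adjacent to $11\Lambda$, the probability of leaving $[-r,r]^2$ before hitting $7\Lambda$ is at most $C/\log(r/N)\leq\delta:=C(a)/\log n$. Thus $\p(M\geq k)\geq(1-\delta)^k$ for all $k\geq0$.

To prove \eqref{eq:plane2}, choose $k=\lceil C(\eta)\log N\rceil$ so that the minimum in \eqref{eq:mixture} is at most $1/2$ when $M\geq k$. The probability in \eqref{eq:plane2} is then at least $\frac12(1-\delta)^k-o(1)$. This is bounded below because $\delta k\leq C(a,\eta)$.

To prove \eqref{eq:plane1}, we may assume that $n$ is large and $|x|\leq n^{1/4}$, and take $a=1/4$. By comparison with a geometric variable, the expectation in \eqref{eq:mixture} is at most
\[
\delta\sum_{k\geq0}\frac C\eta e^{-ck/\log N}\leq\frac{C\log N}{\eta\log n}.\qedhere
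\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:time}]
Let $k=\lfloor n^{(1+a)/2}\rfloor$. Let $A_i$ be the event that $S_i$ and $S_{i+m}$ are at distance at most $(1+\eta)|S_{i+m}-S_i|$ in the trace of $(S_{i+m},\ldots,S_{i+m+k})$. By the Markov property, the conditional probability of $A_i$ given the first $i+m$ steps is $\p(D_k(0,x)\leq(1+\eta)|x|)$ with $x=S_i-S_{i+m}$.

Fix $a''\in(a/(1+a),1/2)$. We always have $|x|\leq m$, and $|x|\leq k^{a''}$ with probability tending to $1$. Theorem~\ref{thm:plane} therefore gives
\[
\liminf_{n\to\infty}\p(A_0)\geq q_0:=\max\{p(a'',\eta),\,1-2C(\eta)a\}>0.
\]
The events $A_i$ all have the same probability, and $A_i$ and $A_j$ are independent when $|i-j|\geq m+k$. Since $m+k=o(n)$, Chebyshev's inequality shows that with probability tending to $1$ at least $(1-a)q_0n$ of the events $A_0,\ldots,A_{n-m-k}$ occur. We may thus take $q(a,\eta)=(1-a)q_0$.
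\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:torus}]
Let $N'$ be the power of $3$ in $(N/90,N/30]$. Split a geodesic from $x$ to $y$ in the torus into at most $200$ segments, each contained in a box $\Lambda$ of side $N'$. For each such box, $11\Lambda$ and its outer boundary embed in the torus.

From any starting point, the walk completes a $\Lambda$-excursion within $CN^2$ steps with probability at least $1/2$. Hence it completes at least $M=\lfloor ct/N^2\rfloor$ of them by time $t$, except with probability $Ce^{-ct/N^2}$. Apply Theorem~\ref{thm:excursions}, with $\eta/200$ in place of $\eta$, to the first $M$ excursions and the endpoints of each segment. The result follows from the triangle inequality and a union bound.
\end{proof}

\end{document}
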